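\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,vmargin={3.5cm,3.5cm},hmargin={2.5cm,2.5cm}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{\bf Geodesics in random planar triangulations:\\ from skeletons to highways}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the geodesics of a uniform triangulation of the sphere with $n$ vertices merge exactly, at all scales and whatever their endpoints. With high probability, for every ball of radius $r$, a set of $(\log n)^{O(1)}$ vertices meets all the geodesics of length $r$ that intersect the ball. Two geodesics that stay within distance $w$ along a length $w(\log n)^{O(1)}$ share a positive proportion of their vertices. These are lattice counterparts of the strong confluence theorem of Miller and Qian for the Brownian map. It follows that the graph distance is the minimum of polylogarithmically many spanning tree distances. It can also be computed exactly from vertex labels of polylogarithmic length, whereas general planar graphs require labels of polynomial length. The main tool is Krikun's skeleton decomposition.
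\end{abstract}

\section{Introduction and main results}

Random planar maps are discrete models of random surfaces, and Le Gall \cite{LGbm} and Miermont \cite{Mi} proved that they converge, as metric spaces, to the Brownian map. Much of what is known about their metric comes from bijections with labelled trees, such as the one in \cite{BDG}. These bijections record the distances to one distinguished vertex. A recurring difficulty is that they say little about the geodesics between two other vertices.

The characteristic feature of geodesics in this geometry is confluence. For geodesics aimed at one typical point, it was proved by Le Gall \cite{LGgeo} in the Brownian map. For geodesic rays of infinite maps, see \cite{CMM,CM}. After work of Angel, Kolesnik and Miermont \cite{AKM}, Miller and Qian \cite{MQ} treated all the geodesics of the Brownian map at once. They showed that two geodesics which are close to each other coincide away from their endpoints, and that the union of the interiors of all geodesics has dimension one.

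For a map with $n$ vertices, continuum results of this kind only locate geodesics up to an error $o(n^{1/4})$. They cannot tell whether two geodesics actually meet. For instance, the Cartesian product of the map with a path of length $n^{1/5}$ has the same scaling limit as the map, and contains $n^{1/5}$ disjoint parallel copies of each of its geodesics.

\bigskip

In this work we prove exact confluence in the discrete model, simultaneously for all geodesics. We rely on the skeleton decomposition, introduced by Krikun \cite{Kr} and developed by Curien and Le Gall \cite{CLG}, and in particular on the geodesic slices whose volumes were computed by M\'enard \cite{Me}.

Let $\mathbf T_n$ be a uniform rooted triangulation of the sphere with $n$ vertices, loops and multiple edges being allowed. We write $d$ for its graph distance and $B(z,r)$ for the set of vertices at distance at most $r$ from $z$. A \emph{geodesic} is any shortest path: no rule is used to break ties. In the next three theorems and in Corollary \ref{cor:main}, $A$ and $c$ are positive absolute constants, and the statements hold with probability at least $1-\exp(-c\log^2n)$ for all large $n$.

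\begin{theorem}\label{th:highway}
For every vertex $z$ of $\mathbf T_n$ and every integer $r\ge1$, there is a set of at most $(\log n)^A$ vertices that meets every geodesic of length $r$ intersecting $B(z,r)$. For some $z$ and $r$, at least $c\log n$ vertices are needed.
\end{theorem}

Together with the volume bounds of Section \ref{sec:vol}, this says that the \emph{highway dimension} of $\mathbf T_n$ is polylogarithmic. This parameter was introduced by Abraham, Fiat, Goldberg and Werneck \cite{AFGW} to explain why shortest paths are easy to compute in road networks. It is of order $\sqrt n$ for a square grid with $n$ vertices. Theorem \ref{th:highway} leads to a short and exact description of all the distances in $\mathbf T_n$.

\begin{corollary}\label{cor:main}
\begin{enumerate}
\item There are at most $(\log n)^A$ spanning trees of $\mathbf T_n$ such that any two vertices are joined, in one of these trees, by a geodesic of $\mathbf T_n$.
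\item Each vertex $u$ has a set $S(u)$ of at most $(\log n)^A$ vertices such that every geodesic between two vertices $u$ and $v$ meets $S(u)\cap S(v)$. In particular, the vertices can be given labels of $O((\log n)^{A+1})$ bits such that $d(u,v)$ is computed exactly from the labels of $u$ and $v$ alone.
\item For every $r\ge1$, every ball of radius $r$ contains at most $r(\log n)^A$ midpoints of geodesics of length $2r$.
\end{enumerate}
\end{corollary}

Typical triangulations are therefore very different from arbitrary planar graphs. Unweighted planar graphs may require exact distance labels of $\Omega(n^{1/3})$ bits \cite{GPPR}. Since trees have labels of $O(\log^2n)$ bits, they may also require polynomially many spanning trees. The passage from hitting sets to labels is the one of \cite{AFGW}; see \cite{KV} for another sufficient condition when shortest paths are unique. The third statement is a lattice version of the dimension one theorem of \cite{MQ}.

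\bigskip

Two close discrete geodesics cannot be expected to coincide, because there are many geodesics with the same endpoints (see \cite{BGgeo}). The appropriate form of strong confluence is that they share a positive proportion of their vertices.

\begin{theorem}\label{th:confl}
Let $w\ge1$ be an integer and let $\gamma,\gamma'$ be any geodesics of $\mathbf T_n$. If $\gamma$ has length $D\ge w(\log n)^A$ and each of its vertices is within distance $w$ of $\gamma'$, then $\gamma$ and $\gamma'$ have at least $2D/5$ vertices in common.
\end{theorem}

Both theorems come from the fact that even paths which are only almost geodesic are rigid at the scale of the lattice.

\begin{theorem}\label{th:almost}
For any vertices $x,y$ of $\mathbf T_n$ at distance $D\ge(\log n)^A$, there is a family $\Gamma(x,y)$ of at most $(\log n)^A$ geodesics, ending at $x$ and of length at most $D$, with the following property. Every path from $y$ to $x$ of length at most $(1+(\log n)^{-A})D$ visits at least $2D/5$ distinct vertices lying on geodesics of $\Gamma(x,y)$.
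\end{theorem}

In the opposite direction, Miller, Ransford and Yip \cite{MRY} used the skeleton to construct almost geodesic detours at all scales.

Our results carry over to the Uniform Infinite Planar Triangulation (UIPT) \cite{AS}.

\begin{corollary}\label{cor:uipt}
Almost surely, for all large $k$, the upper bound of Theorem \ref{th:highway} and Theorems \ref{th:confl} and \ref{th:almost} hold in the type I UIPT, with $n$ replaced by $k^{12}$, for $r\le k$ and for $x,y,z,\gamma,\gamma'$ in the ball of radius $k$ around the root.
\end{corollary}

The exponent $A$ given by our proof is large, and we have not tried to optimize it. We do not know whether the order $\log n$ is the correct one in Theorem \ref{th:highway}.

\bigskip

Let us outline the method. Any geodesic is almost a geodesic towards a point of a sparse net, so it is enough to understand almost geodesic paths towards the root. The main observation is that the slice of a single tree of the skeleton, once its two sides are glued, is a pointed triangulation of a polygon. The distances from the top of the slice to its base can then be compared with a random walk bridge, and an almost geodesic path can only reach the base where this bridge is near its minimum. Such paths are thus confined to a small part of each layer, and this part is known before the next layers are revealed. Hence they rarely meet a tall tree of the skeleton. Using this at all scales brings them within polylogarithmic distance of a leftmost geodesic. A branching process with immigration then forces exact contacts.

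The paper is organized as follows. Section \ref{sec:prel} collects enumeration results and properties of the skeleton. Section \ref{sec:vol} gives uniform bounds on the volume of balls. Section \ref{sec:almost} studies almost geodesic paths. Theorems \ref{th:confl} and \ref{th:almost} are proved in Section \ref{sec:confl}, and Theorem \ref{th:highway} and the corollaries in Section \ref{sec:highway}.

\section{Preliminaries}\label{sec:prel}

The letters $c,C$ denote positive absolute constants that may change from line to line. We always assume that $n$ is large, and we set
\[
J=\lceil\log n\rceil^2 .
\]
An event is \emph{negligible} if its probability is at most $C\exp(-cJ)$. A union of $n^C$ uniformly negligible events is negligible.

\subsection{Generating series}

Let $\mathcal T_{j,p}$ be the set of rooted triangulations of the $p$-gon (with simple boundary) having $j$ inner vertices. The single edge counts as a triangulation of the $2$-gon. Doubling the root edge and inserting a loop identifies rooted triangulations of the sphere having $n$ vertices with $\mathcal T_{n-1,1}$, without changing distances. Put
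\[
\rho=\frac1{12\sqrt3},\qquad \alpha=\frac1{12},\qquad Z_p=\sum_{j\ge0}|\mathcal T_{j,p}|\rho^j,\qquad Z(u)=\sum_{p\ge1}Z_pu^{p-1}.
\]
By \cite[Section 2.1]{CLG}, the series $Z$ has radius of convergence $\alpha$, and
\begin{gather}
\frac\rho u+Z(u)=\frac12+\frac{\rho}{2u}+\frac{(\alpha-u)^{3/2}}{u}\qquad(0<u\le\alpha),\label{eq:Z}\\
c\le\frac{|\mathcal T_{j,p}|}{\sqrt p\,\alpha^{-p}\rho^{-j}j^{-5/2}}\le C\qquad(j\ge1,\ p\le4\sqrt j).\label{eq:count}
\end{gather}

We also use two consequences of the bijection between pointed maps and mobiles \cite{BDG}; see \cite[Sections 2 and 6]{BG}. In this bijection, the labelled vertices of the mobile are the vertices of the map other than the pointed one, and their labels are their distances to it.

\medskip\noindent\textbf{(M1)} Given weights $t_\ell\ge0$, consider the smallest solution in $[0,\infty]$ of
\begin{equation}\label{eq:mobile}
R_0=0,\qquad R_\ell=t_\ell+R_\ell(S_\ell+S_{\ell-1})\ \ (\ell\ge1),\qquad S_\ell=S_\ell^2+R_\ell+R_{\ell+1}\ \ (\ell\ge0).
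\end{equation}
Give a rooted triangulation of the sphere with root vertex $x$ the weight $\prod_{v\ne x}t_{d(x,v)}$. Then the total weight of those whose root edge is not a loop is at most $R_1$.

\medskip\noindent\textbf{(M2)} Let $R=1/12$ and $S=(3-\sqrt3)/6$, which solve $R=\rho+2RS$ and $S=S^2+2R$. A \emph{triangulation with general boundary} is a rooted map whose faces are triangles except for the root face, which need not be simple. Give it weight $\rho^{\#\mathrm{vertices}-1}$. Fix a walk of length $k$ from $0$ to $0$ with steps in $\{-1,0,1\}$, having $k_-$ negative steps and $k_0$ null steps. Consider the pointed triangulations with general boundary of length $k$ in which the distance to the pointed vertex, read along the boundary, has the increments of this walk. Their total weight is at most $R^{k_-}S^{k_0}$.

\subsection{Skeleton decomposition of finite triangulations}

We recall what we need from \cite[Section 2.2]{CLG} and \cite[Sections 2.2 and 5.1]{Me}. Let $x,y$ be vertices at distance $D$. Root the triangulation at an edge starting from $x$, and view it as a triangulation of the $1$-gon. For $1\le h<D$, remove the faces incident to a vertex at distance less than $h$ from $x$. The \emph{hull} of radius $h$ is the complement of the remaining component that contains $y$. Its boundary $\partial_h$ is an oriented simple cycle whose vertices are at distance $h$ from $x$, and every path from $y$ to $x$ meets it. We let $\partial_0$ be the root loop. We call $h$ the \emph{level} of $\partial_h$, and think of $x$ as the bottom.

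Each edge $f$ of $\partial_h$, $h\ge1$, has some number $i\ge0$ of \emph{children}, which are consecutive edges of $\partial_{h-1}$. These families partition $\partial_{h-1}$ in cyclic order. The region between the two cycles contains, for each $f$, a \emph{down triangle} resting on $f$ and a \emph{slot}. The slot is a triangulation of the $(i+2)$-gon, bounded by the children of $f$ and by two edges issued from the initial vertex $v$ of $f$. All edges from $v$ to $\partial_{h-1}$ belong to this slot. The forest obtained in this way, decorated with its slots, is the \emph{skeleton}. It encodes the hull bijectively. More generally, a decorated forest of height $t$ encodes a triangulated annulus of height $t$. An edge \emph{survives $t$ generations} if it has a descendant $t$ levels below.

With $f$ and $v$ as above, the \emph{leftmost geodesic} from $v$ to $x$ first steps to the vertex of $\partial_{h-1}$ where the (possibly empty) family of children of $f$ begins, and continues by the same rule. We write $g_{h'}(v)$ for its vertex on $\partial_{h'}$, for $h'\le h$.

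An \emph{arc} of $\partial_h$ always includes its endpoints, and may be a single vertex or the whole cycle. The descendants of an arc $I$ at level $h'$ form an arc that contains $g_{h'}(v)$ for all $v\in I$. Two vertices of $\partial_h$ have the same image under $g_{h-t}$ if and only if one of the two arcs between them has no edge surviving $t$ generations.

The \emph{slice of depth $t$} of $I$ consists of the down triangles and slots of the descendants of $I$ in generations $0,\dots,t-1$. It is bounded by $I$, by two leftmost geodesics called its \emph{sides}, and by an arc of $\partial_{h-t}$ called its \emph{base}. When we measure distances in a slice, we cut it open along its sides.

\subsection{A branching process}

Let $\mathbb P_{q,H}$ be the law of the decorated forest with $q$ roots at level $H$, stopped at level $0$, in which each edge independently has $i$ children and a given slot of $\mathcal T_{j,i+2}$ with probability
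\begin{equation}\label{eq:law}
\alpha^{i-1}\rho^{j+1}.
\end{equation}
By \cite[Lemmas 1 and 3]{Me}, this is a critical branching process, and
\begin{equation}\label{eq:surv}
\mathbb P(\text{a given edge survives $t$ generations})=(t+1)^{-2}.
\end{equation}
The \emph{past} at level $h$ consists of the offspring and the slots of all edges of level greater than $h$. Given the past, the edges of $\partial_h$ generate independent decorated trees.

\begin{lemma}\label{lem:transfer}
Let $\mathcal A$ be a set of decorated forests. The probability that some hull of $\mathbf T_n$, for some choice of the root edge and of $y$, has its skeleton in $\mathcal A$ is at most $Cn^6\max_{q,H\le n}\mathbb P_{q,H}(\mathcal A)$.
\end{lemma}

\begin{proof}
Let $\Delta$ be a possible hull, with radius $H$, perimeter $q$ and $|\Delta|$ vertices. By \eqref{eq:law}, its skeleton has probability $\alpha^{1-q}\rho^{|\Delta|-1}$ under $\mathbb P_{q,H}$. The probability that $\Delta$ is a hull of $\mathbf T_n$ for the original root is at most
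\[
\frac{|\mathcal T_{n-|\Delta|,q}|}{|\mathcal T_{n-1,1}|}\le Cn^{5/2}Z_q\,\rho^{|\Delta|}\le Cn^{5/2}\alpha^{1-q}\rho^{|\Delta|-1},
\]
because $Z(\alpha)<\infty$. Sum over $\Delta$, $q$ and $H$. Then use invariance under re-rooting at the fewer than $6n$ oriented edges.
\end{proof}

To show that a property of skeletons fails in $\mathbf T_n$ only on a negligible event, simultaneously for all $x$ and $y$, it is therefore enough to work under $\mathbb P_{q,H}$. We only need to consider forests in which every level has between $1$ and $n$ edges. Vertices and arcs are then specified by levels and ranks, so union bounds over them are harmless.

An arc is a \emph{$t$-barrier} if the sides of its slice of depth $t$ are at distance more than $2t$ in the slice. A $t$-barrier has an edge surviving $t$ generations, since otherwise the sides meet.

The lower half-plane triangulation is the map encoded by a two-sided sequence of independent decorated trees. Curien and Le Gall \cite[Proposition 15]{CLG} proved that there is an integer $K$ such that, for every $r\ge1$, with probability at least $1/2$, all boundary vertices at least $Kr^2$ edges away from its root vertex are at distance at least $r$ from it. If an arc is not a $t$-barrier, its endpoints are at distance at most $4t$. Taking $r=5t$ and $\kappa=25K$, we see that an arc with $\kappa t^2$ edges is a $t$-barrier with probability at least $1/2$.

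For $v\in\partial_h$, let $W(v,t)$ be the arc formed by the $\kappa Jt^2$ edges on each side of $v$, or the whole cycle if it has at most $2\kappa Jt^2$ edges.

\begin{lemma}\label{lem:basic}
Outside a negligible event, the following holds for all $x,y$ and $1\le t\le h<d(x,y)$.
\begin{enumerate}
\item[(a)] The cycle $\partial_h$ has at most $J(h+1)^2$ edges.
\item[(b)] In an arc of $\partial_h$ with $k$ edges, at most $J(1+k/t^2)$ edges survive $t$ generations.
\item[(c)] Every arc of $\partial_h$ with $\kappa Jt^2$ edges contains a $t$-barrier.
\item[(d)] A path of length at most $2t$ that starts at $v\in\partial_h$ and stays in the annulus between $\partial_h$ and $\partial_{h-t}$ stays in the slice of depth $t$ of $W(v,t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In a hull, only one edge of $\partial_h$ survives $h$ generations. If $\partial_h$ has $k$ edges, this has probability at most $k(1-(h+1)^{-2})^{k-1}$, which gives (a). In (b), the count $X$ is binomial with mean at most $k/t^2$, so $\mathbb E[\exp X]\le\exp(2k/t^2)$. For (c), split the arc into $J$ arcs with $\kappa t^2$ edges, whose slices are independent.

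For (d), assume that $W(v,t)$ is not the whole cycle. The universal cover of the annulus is a strip tiled by slices, and by (c) there is a barrier in $W(v,t)$ on each side of $v$. To leave the slice of $W(v,t)$, the lifted path would have to cross the slice of one of these barriers from side to side.
\end{proof}

\section{Ball volume}\label{sec:vol}

It is well known that balls of radius $r$ have volume about $r^4$. We need a version that is uniform over all balls with polylogarithmic errors, so we give a proof.

\begin{proposition}\label{prop:vol}
Outside a negligible event, for all $x$ and $r\ge1$, we have $|B(x,r)|\le Jr^4$, and also $|B(x,r)|\ge c(r/J)^4$ unless $B(x,r)$ contains every vertex. Consequently, for $1\le\delta\le r$, a subset of a ball of radius $r$ whose points are at mutual distances at least $\delta$ has at most $CJ^5(r/\delta)^4$ elements.
\end{proposition}

\begin{proof}
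\emph{Upper bound.} In (M1), take $t_\ell=\rho(1+1/(64r^4))$ for $\ell\le r$ and $t_\ell=\rho$ otherwise. With $u=\ell+r$, set
\[
\bar R_\ell=R\Big(1-\frac1{2u^2}\Big),\qquad \bar S_\ell=S-\frac1{4\sqrt3\,u(u+1)} .
\]
These numbers are positive. A direct computation gives, for $\ell\ge1$ and $\ell\ge0$ respectively,
\begin{align*}
\bar R_\ell(1-\bar S_\ell-\bar S_{\ell-1})&=\rho\Big(1+\frac1{4u^2(u^2-1)}\Big)\ge t_\ell,\\
\bar S_\ell(1-\bar S_\ell)&=\bar R_\ell+\bar R_{\ell+1}+\frac{R}{4u^2(u+1)^2}.
\end{align*}
Thus $(\bar R,\bar S)$ dominates the smallest solution of \eqref{eq:mobile}, and $R_1\le R$. By \eqref{eq:count}, the probability that the root edge of $\mathbf T_n$ is not a loop and that the ball of radius $r$ around its origin has more than $Jr^4$ vertices is at most
\[
Cn^{5/2}\big(1+1/(64r^4)\big)^{-Jr^4}.
\]
This is negligible, and we conclude by re-rooting.

\emph{Lower bound.} Call a slot a $k$-slot if it has between $k^4$ and $2k^4$ inner vertices. By \eqref{eq:law} and \eqref{eq:count}, the expected number of children of an edge, counted only when its slot is a $k$-slot, is at least
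\[
c\sum_{k^2\le i\le2k^2}i^{3/2}\sum_{k^4\le j\le2k^4}j^{-5/2}\ge c/k .
\]
The probability that a given edge starts a line of descent of $kJ$ generations without a $k$-slot is thus at most $(1-c/k)^{kJ}$. So, outside a negligible event, for all $x,y,k$, any $kJ$ consecutive levels in $[1,d(x,y)-1]$ carry a $k$-slot.

We may assume that $r\ge10J$. Let $k=\lfloor r/(10J)\rfloor$, take $y$ with $d(x,y)>r$, and pick a $k$-slot at a level at most $kJ$. Suppose that it has an inner vertex $y'$ with $d(x,y')>r$. In the skeleton of $(x,y')$, everything above level $kJ+1$ lies inside this slot. But this part of the skeleton contains a $2k$-slot, which has too many vertices. Hence $B(x,r)$ contains the whole $k$-slot.

The last assertion follows by considering disjoint balls of radius $\lfloor\delta/3\rfloor$.
\end{proof}

\section{Almost geodesic paths}\label{sec:almost}

\subsection{The slice of a single tree}

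Fix integers $t,a\ge1$ and an edge $f$ that survives $t$ generations. A vertex of the base of its slice of depth $t$ is \emph{exposed} if it is within distance $t+a$ of an endpoint of $f$ in the slice. The next lemma is the main estimate of the paper. It is important that the bound does not depend on $t$.

\begin{lemma}\label{lem:exposed}
Under $\mathbb P_{1,t}$, the probability that the root survives $t$ generations and that the exposed vertices cannot be covered by $J+2$ arcs with at most $a^2$ edges is at most $C\exp(-cJ)$.
\end{lemma}

\begin{proof}
Call a pointed map with a boundary \emph{spread} if the following boundary corners cannot be covered by $J$ boundary arcs of length at most $a^2$: those whose distance to the pointed vertex exceeds the minimum over the boundary by at most $a$.

\emph{From slices to polygons.} Suppose that the base has $p$ edges. Glue the two sides of the slice, so that its top edge becomes a loop. Inside this loop, add a vertex $o$ and an edge joining it to the vertex of the loop. We obtain a triangulation of the $p$-gon, pointed at the vertex $o$, which is at distance $t+1$ from the boundary. On the event of the lemma it is spread. Indeed, gluing can only decrease distances, and cutting the boundary open again costs at most two more arcs.

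If this triangulation has $j$ inner vertices, the slice has probability $\alpha^{p-1}\rho^{j-1}$. By the skeleton bijection, distinct pairs made of a slice and an edge of its base give distinct rooted pointed triangulations. The probability we want is therefore at most
\begin{equation}\label{eq:simple}
C\sum\frac1p\,\alpha^p\rho^j,
\end{equation}
where the sum is over spread rooted triangulations of polygons pointed at an inner vertex.

\emph{From simple to general boundaries.} Let $\zeta=1/(S+2\sqrt R)=6/(3+\sqrt3)$. Let $G$ be the sum of $\zeta^{\mathrm{length}}\rho^{\#\mathrm{vertices}-1}$ over triangulations with general boundary, including the map reduced to a vertex. Any other such map is a triangulation of a polygon containing the root edge, with a triangulation with general boundary attached at each boundary vertex. So $G$ is the smallest nonnegative solution of
\[
G=1+\zeta G\,Z(\rho\zeta G).
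\]
With $u=\rho\zeta G$, this reads $1/\zeta=\rho/u+Z(u)$. By \eqref{eq:Z}, the right-hand side is strictly decreasing on $(0,\alpha]$ and equals $1/\zeta$ at $\alpha$. Hence $\alpha=\rho\zeta G$.

We can thus write $\alpha^p\rho^j=\zeta^p\rho^{p+j}G^p$, and interpret $G^p$ as attaching a triangulation with general boundary at each boundary vertex of the polygon. This changes neither the distances from $o$ to the old vertices nor the minimal distance from $o$ to the boundary, so the new map is still spread. The polygon is recovered as the piece that contains $o$. Moving the root from one of the $p$ edges of the polygon to any edge of the new boundary, we bound \eqref{eq:simple} by
\[
C\sum\frac1k\,\zeta^k\rho^{\#\mathrm{vertices}-1},
\]
where the sum is over spread pointed triangulations with general boundary, and $k$ is the length of the boundary.

\emph{A random walk estimate.} Let $X$ be the centered walk started at $0$ with steps $-1,0,1$ of probabilities $\zeta\sqrt R,\zeta S,\zeta\sqrt R$. We apply (M2). A bridge of length $k$ has at most $k$ cyclic shifts, and at least one of them is nonnegative. The last sum is therefore at most
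\[
\sum_{k\ge1}\mathbb P\big(X_k=0,\ X_i\ge0\text{ for all }i\le k,\ \sigma_J\le k\big),
\]
where $\sigma_0=0$ and $\sigma_{m+1}$ is the first time $i>\sigma_m+a^2$ with $X_i\le a$. From any point of $[0,a]$, the walk becomes negative within $a^2+1$ steps with probability at least $c$. So it reaches time $\sigma_J$ without becoming negative with probability at most $(1-c)^J$. From then on, the expected number of visits to $0$ before it becomes negative is at most $1/(\zeta\sqrt R)$. The lemma follows.
\end{proof}

For $v\in\partial_h$ and $1\le t\le h$, let $\mathcal R(v,t,a)$ be the set of vertices of $\partial_{h-t}$ that can be reached from $v$ by a path of length less than $t+a$ staying in the annulus between $\partial_h$ and $\partial_{h-t}$. Put $\mathcal R(v,0,a)=\{v\}$. This set is determined by the past at level $h-t$.

\begin{lemma}\label{lem:reach}
Outside a negligible event, for all $x,y,v$ and $t\ge a\ge1$, the set $\mathcal R(v,t,a)$ can be covered by $CJ^3$ arcs with at most $a^2$ edges.
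\end{lemma}

\begin{proof}
By Lemmas \ref{lem:transfer} and \ref{lem:exposed}, we may assume that for all edges and all $t,a\le n$, the exposed vertices are covered by $J+2$ such arcs. Consider a path as in the definition, ending at $u$. By Lemma \ref{lem:basic}(c,d), $u$ belongs to the base of the slice of an edge $f$ of $W(v,t)$ that survives $t$ generations. By Lemma \ref{lem:basic}(b), there are at most $CJ^2$ such edges.

It remains to check that $u$ is exposed for $f$. This is clear if $u$ is on a side of the slice of $f$. Otherwise, consider the last visit of the path to one of the sides, say at level $h-k$. The path has made at least $k$ steps by then, and afterwards it stays in the slice. Following the side for $k$ steps and then the path, we join an endpoint of $f$ to $u$ in fewer than $t+a$ steps.
\end{proof}

\subsection{Meeting tall trees}

Fix $v\in\partial_h$ and $1\le a\le r$. For $i\ge0$ such that $h-ia\ge r$, let $F_i$ be the set of edges of the arcs $W(u,a)$ with $u\in\mathcal R(v,ia,a)$. We say that the level $h-ia$ is \emph{open} for $(v,a,r)$ if some edge of $F_i$ survives $r$ generations.

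\begin{lemma}\label{lem:open}
Outside a negligible event, for all $x,y,v,a,r$ and $\ell\le h$, the open levels in $[h-\ell,h]$ can be covered by $CJ^4(1+a\ell/r^2)$ intervals of length $r$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:reach}, we may assume that $|F_i|\le C_0J^4a^2$ in $\mathbf T_n$, for an absolute constant $C_0$. Under $\mathbb P_{q,H}$, replace $F_i$ by the empty set when this bound fails. Since $F_i$ is determined by the past at level $h-ia$, \eqref{eq:surv} shows that this level is open with conditional probability at most $C_0J^4a^2/r^2$.

Split the levels into blocks $(h-(b+1)r,h-br]$, $b\ge0$. Given the past at level $h-br$, block $b$ contains an open level with probability at most $\eta=2C_0J^4a/r$. This event is determined by the past at level $h-(b+2)r$. Hence the number $X$ of such blocks, among those with $b\le\ell/r$ and $b$ of a given parity, satisfies
\[
\mathbb E[\exp X]\le\exp\big(2\eta(1+\ell/r)\big).
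\]
The event $X>2\eta(1+\ell/r)+J$ is therefore negligible.
\end{proof}

\subsection{Following leftmost geodesics}

From now on we set
\[
s=J^6,\qquad\tau=J^7.
\]
Let $\pi$ be a path from $y$ to $x$, and $D=d(x,y)$. Its \emph{excess} $E$ is its length minus $D$. For $h<D$, we write $\pi(h)$ for its first vertex on $\partial_h$. Let $n_h$ be the number of times at which $\pi$ is at distance $h$ from $x$. Then $n_h\ge1$ for $0\le h\le D$, and $\sum_{h=0}^D(n_h-1)\le E$.

We call the level $h$ \emph{clean} if $n_h=1$. Suppose that $h'<h<D$ are clean. The part of $\pi$ from $\pi(h)$ to $\pi(h')$ consists of all the times at which the distance to $x$ is in $[h',h]$. It stays in the annulus between $\partial_h$ and $\partial_{h'}$, and its length is $h-h'+\sum_{h'<k<h}(n_k-1)$.

For $M>s$, a level $h\ge0$ is \emph{$M$-regular} for $\pi$ if $h+M<D$ and all the vertices of $\pi$ on the cycles $\partial_{h+s},\dots,\partial_{h+M}$ have the same image under $g_h$.

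\begin{proposition}\label{prop:regular}
Outside a negligible event, for all $x,y$, all $M>s$ and all paths $\pi$ from $y$ to $x$, at most $D/J+J^{11}(E+M)$ levels in $[0,D]$ are not $M$-regular.
\end{proposition}

\begin{proof}
We may assume that $M\le D$. For $r\ge s$, call a level $h$ \emph{$r$-stable} if $r\le h<D$ and all the vertices of $\pi$ on $\partial_h\cup\partial_{h-1}$ have the same image under $g_{h-r}$. We first show that the levels of $[0,D-1]$ which are not $r$-stable can be covered by
\begin{equation}\label{eq:unstable}
CJ^4\Big(\frac D{sr}+\frac{sE}r+1\Big)
\end{equation}
intervals of length $r$.

Let $a=\lfloor r/s\rfloor$. Going down from level $D-1$, split the levels into intervals, closing an interval as soon as the sum of $n_h-1$ over it reaches $a$. There are at most $E/a+1$ intervals. Let $I$ be one of them with its lowest level removed, so that $\sum_{h\in I}(n_h-1)<a$. Fewer than $a$ levels of $I$ are not clean. Hence there is a residue class modulo $a$ whose elements $h_0>h_1>\dots>h_k$ in $I$ are all clean. At most $a$ levels at each end of $I$ lie outside $(h_k,h_0]$. (If the class misses $I$, then $I$ has fewer than $a$ levels and there is nothing to do.)

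Put $v=\pi(h_0)$. Then $\pi(h_i)\in\mathcal R(v,ia,a)$ for every $i$. The part of $\pi$ from $\pi(h_i)$ to $\pi(h_{i+1})$ has length less than $2a$, so by Lemma \ref{lem:basic}(d) it stays in the slice of $W(\pi(h_i),a)$. Suppose that $h_i\ge r$ is not open for $(v,a,r)$. Then no edge of this arc survives $r$ generations, and all the vertices of $\pi$ on the cycles with level in $[h_{i+1},h_i]$ have the same image under $g_{h_i-r}$. So all the levels of $(h_{i+1},h_i]$ which are at least $r$ are $r$-stable. Applying Lemma \ref{lem:open} in each interval and summing gives \eqref{eq:unstable}.

Now let $r$ range over the numbers $2^is\le M$, $i\ge0$. There are at most $2\log n$ of them. Suppose that $h+M<D$ and that, for each $r$, all the levels of $(h+r,h+2r]$ below $D$ are $r$-stable. Then, for every $h'\in(h+s,h+M]$, the vertices of $\pi$ on $\partial_{h'}\cup\partial_{h'-1}$ have the same image under $g_h$. So $h$ is $M$-regular. Each interval counted in \eqref{eq:unstable} rules out at most $3r$ values of $h$. The number of levels that are not $M$-regular is thus at most $CJ^4(\log n)(D/s+sE+M)$, which proves the claim.
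\end{proof}

\section{Confluence}\label{sec:confl}

\subsection{Pinch points}

A path is \emph{descending} if its successive vertices lie on successive cycles $\partial_h,\partial_{h-1},\dots$. A vertex $u\in\partial_h$, with $h\ge\tau$, is \emph{pinching} if every descending path of length $\tau$ started in $W(u,s)$ ends at $g_{h-\tau}(u)$.

\begin{lemma}\label{lem:pinch}
Outside a negligible event, for all $x,y$, among any $J^8$ consecutive vertices of level at least $\tau$ on a leftmost geodesic, at least $0.44J^8$ are pinching.
\end{lemma}

\begin{proof}
Let $I_0=W(u,s)$. Given an arc $I_j$ of $\partial_{h-j}$, add to it the edge that follows it (unless it is the whole cycle), and let $I_{j+1}$ be the arc formed by the children of the result. A descending step from a vertex $v$ lies in the slot of the edge starting at $v$. So a descending path started in $I_0$ is in $I_j$ after $j$ steps. In particular, $u$ is pinching if $I_\tau$ has no edge.

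The number $|I_j|$ of edges of $I_j$ is a branching process with at most one immigrant per generation. Let $Y_j=(1-(\tau-j+1)^{-2})^{|I_j|}$. By \eqref{eq:surv}, this is the conditional probability that $I_j$ has no descendant at level $h-\tau$. The expectation of $Y_{j+1}$ given the past at level $h-j$ is at least $(1-(\tau-j+1)^{-2})Y_j$. Hence, given the past at level $h$, the probability that $I_\tau$ has no edge is at least
\[
\Big(1-\frac1{(\tau+1)^2}\Big)^{2\kappa Js^2}\prod_{k\ge2}\Big(1-\frac1{k^2}\Big)\ge\frac12\Big(1-\frac{2\kappa}J\Big)\ge0.45 .
\]
This event is determined by the past at level $h-\tau$. We declare that it holds if the forest is already extinct at level $h$.

Split the $J^8$ vertices into $\tau$ classes of $J$ vertices according to their level modulo $\tau$. In each class, the number of successes dominates a binomial variable with parameters $J$ and $0.45$. It is less than $0.44J$ only with negligible probability.
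\end{proof}

Until the end of the proof of Corollary \ref{cor:main}, we work outside all the negligible events introduced so far.

For a level $h$, let $\hat h$ be the smallest multiple of $J^8$ which is at least $h+\tau$. We say that $h$ is \emph{narrow} for a path $\pi$ from $y$ to $x$ if $\hat h<D$ and $g_{h+\tau}(\pi(\hat h))$ is pinching. By Lemma \ref{lem:pinch},
\begin{equation}\label{eq:narrow}
\text{at least }0.44(D-2J^8)\text{ levels are narrow for }\pi .
\end{equation}

\begin{lemma}\label{lem:lock}
Let $\pi,\pi'$ be paths from $y$ to $x$, and let $h$ be narrow for $\pi$. Suppose that the levels in $[h,h+\tau]$ are clean for $\pi'$, and that $\pi'(h+\tau)$ and $\pi(\hat h)$ have the same image under $g_{h+\tau-s}$. Then $\pi'(h)=g_h(\pi(\hat h))$.
\end{lemma}

\begin{proof}
Let $u=g_{h+\tau}(\pi(\hat h))$. One of the arcs between $u$ and $\pi'(h+\tau)$ has no edge surviving $s$ generations. By Lemma \ref{lem:basic}(c), $\pi'(h+\tau)\in W(u,s)$. The path $\pi'$ is descending from level $h+\tau$ to level $h$, and $u$ is pinching.
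\end{proof}

\subsection{Proofs of Theorems \ref{th:confl} and \ref{th:almost}}

\begin{proof}[Proof of Theorem \ref{th:almost}]
We prove the statement for $D\ge J^{21}$ and paths with excess $E\le D/J^{12}$, with a family of at most $J^{39}$ geodesics.

Let $m=\lfloor D/J^{12}\rfloor$ and $M=2m$. Let $\Gamma(x,y)$ consist of the leftmost geodesics started from the vertices of $g_{k-m}(\partial_k)$, where $k$ ranges over the positive multiples of $m$ less than $D$. The set $g_{k-m}(\partial_k)$ has as many elements as there are edges of $\partial_k$ surviving $m$ generations. By Lemma \ref{lem:basic}(a,b),
\[
|\Gamma(x,y)|\le\frac Dm\,J\Big(1+\frac{JD^2}{m^2}\Big)\le J^{39}.
\]

Let $\pi$ be a path with excess $E\le D/J^{12}$. By Proposition \ref{prop:regular}, at most $4D/J$ levels are not $M$-regular. There are at most $(\tau+1)E$ values of $h$ for which $[h,h+\tau]$ contains a level that is not clean. By \eqref{eq:narrow}, there are therefore at least $2D/5$ narrow levels $h$ such that $h$ and $h+\tau-s$ are $M$-regular and all the levels in $[h,h+\tau]$ are clean.

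Fix such a level, and note that $h+\tau\le\hat h\le h+M$. As $h+\tau-s$ is regular, Lemma \ref{lem:lock} applies with $\pi'=\pi$ and gives $\pi(h)=g_h(\pi(\hat h))$. Pick a multiple $k$ of $m$ in $[h+m,h+2m]$. As $h$ is regular, we get $\pi(h)=g_h(\pi(k))$. So $\pi(h)$ lies on the leftmost geodesic from $g_{k-m}(\pi(k))$, which belongs to $\Gamma(x,y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:confl}]
We prove the statement for $D\ge wJ^{26}$. Let $\gamma$ go from $y$ to $x$, and let $y',x'\in\gamma'$ be within distance $w$ of $y,x$. Let $\pi'$ follow a geodesic from $y$ to $y'$, then $\gamma'$ up to $x'$, then a geodesic to $x$. Its excess is at most $4w$.

We first check that
\begin{equation}\label{eq:close}
d(\gamma(h),\pi'(h))\le6w\qquad\text{for }3w<h<D-3w .
\end{equation}
Let $u\in\gamma'$ be within distance $w$ of $\gamma(h)$. If $y'$ were between $u$ and $x'$ on $\gamma'$, we would have
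\[
h+2w\ge d(u,x')=d(u,y')+d(y',x')\ge(D-h-2w)+(D-2w),
\]
contradicting $h<D-3w$. Similarly, $x'$ is not between $u$ and $y'$. So $u$ is on $\pi'$. After $i$ steps, the distance from $\pi'$ to $x$ is in $[D-i,D-i+4w]$. Thus $u$ and $\pi'(h)$ are visited at most $5w$ steps apart, which gives \eqref{eq:close}.

Let $m=wJ^{13}$ and $M=2m$. Build a path $\pi''$ from $\gamma$ by inserting, at each multiple $k$ of $m$ in $(3w,D-3w)$, a shortest round trip from $\gamma(k)$ to $\pi'(k)$. Its excess is at most $12D/J^{13}$. By Proposition \ref{prop:regular}, all but $CD/J$ levels $j\in[0,D]$ are $M$-regular for both $\pi'$ and $\pi''$ and satisfy $j+M<D-3w$. For such a level, pick a multiple $k$ of $m$ in $[j+m,j+2m]$. The vertex $\pi'(k)$ belongs to both paths. Hence all the vertices of $\gamma$ and of $\pi'$ on $\partial_{j+s},\dots,\partial_{j+M}$ have the same image under $g_j$.

By \eqref{eq:narrow}, there are at least $2D/5$ levels $h\in(w,D-w)$ such that $h$ is narrow for $\gamma$, the level $j=h+\tau-s$ is as above, and all the levels in $[h,h+\tau]$ are clean for $\pi'$. Applying Lemma \ref{lem:lock} to the pairs $(\gamma,\gamma)$ and $(\gamma,\pi')$ gives
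\[
\gamma(h)=g_h(\gamma(\hat h))=\pi'(h).
\]
Since $w<h<D-w$, this vertex is on $\gamma'$.
\end{proof}

\section{Highways}\label{sec:highway}

In this section, \emph{few} means at most $J^C$ for an absolute constant $C$.

\subsection{Hitting all geodesics}

\begin{proof}[Proof of Theorem \ref{th:highway}]
\emph{Disjoint geodesics.} Let $r\ge J^{22}$ and $\delta=\lfloor r/J^{13}\rfloor$. Let $\mathcal N$ be a maximal subset of $B(z,2r)$ with mutual distances at least $\delta$. By Proposition \ref{prop:vol}, it has few elements.

Let $\gamma$ be a geodesic of length $r$ that meets $B(z,r)$. Join its endpoints to points $x,y\in\mathcal N$ by paths of length at most $\delta$. Then $|d(x,y)-r|\le2\delta$, and the resulting path has excess at most $4\delta$. By the proof of Theorem \ref{th:almost},
\begin{equation}\label{eq:third}
\gamma\text{ has at least }r/3\text{ vertices on the geodesics of }\Gamma(x,y).
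\end{equation}
The geodesics of all the families $\Gamma(x,y)$ involved have at most $(2r+1)J^{39}|\mathcal N|^2$ vertices in total. Therefore \emph{any family of vertex-disjoint geodesics of length $r$ meeting a ball of radius $r$ has few elements}. For $r<J^{22}$ this is also true, because the ball has few vertices.

\emph{Reduction to Menger's theorem.} If $r<J^{40}$, the ball $B(z,r)$ itself is a suitable set. Otherwise, let $r'=\lfloor r/J^{40}\rfloor$. By \eqref{eq:third}, $\gamma$ shares at least $r/(3J^{39})$ vertices with a single geodesic ending at $x$. Two of them, say $u$ and $u'$, satisfy
\[
d(u,u')=d(x,u)-d(x,u')\ge2r'.
\]
As $\gamma$ is a geodesic, the distance to $x$ decreases at every step of $\gamma$ from $u$ to $u'$. So, for some $i\ge0$ with $(i+1)r'\le2r$, $\gamma$ contains a member of the family $\mathcal P(x,i)$ of paths that go in $r'$ steps from distance $(i+1)r'$ to distance $ir'$ from $x$.

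There are few pairs $(x,i)$. The members of $\mathcal P(x,i)$ are geodesics of length $r'$ in $B(x,2r)$, and this ball is covered by few balls of radius $r'$. By the first step, $\mathcal P(x,i)$ contains only few pairwise disjoint paths. Now $\mathcal P(x,i)$ is the set of \emph{all} directed paths between two spheres around $x$, in the directed graph formed by the edges along which the distance to $x$ decreases. By Menger's theorem, a set of few vertices meets all its members. The union of these sets over $(x,i)$ proves the upper bound.

\emph{Lower bound.} Let $k=\lfloor(\log n)/100\rfloor$. Join two vertices to all the vertices of a cycle of length $2k$, and open one edge of this triangulation into a $2$-gon. The resulting element of $\mathcal T_{2k,2}$ contains $k$ disjoint edges whose endpoints have a common neighbour. By \eqref{eq:law}, it is the slot of the first edge of a given level with conditional probability at least $n^{-1/10}$. By Proposition \ref{prop:vol}, $\mathbf T_n$ has a hull of radius at least $n^{1/5}$. By Lemma \ref{lem:transfer}, this slot occurs in it outside a negligible event. For $r=1$ and a suitable $z$, at least $k$ vertices are then needed.
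\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $r\le n$ be a power of $2$. Choose a maximal set of vertices $z$ at mutual distances at least $r$. Let $H_r$ be the union of the corresponding sets given by Theorem \ref{th:highway}, each of which may be taken inside $B(z,2r)$. Then $H_r$ meets every geodesic of length $r$. By Proposition \ref{prop:vol}, it has few points in any ball of radius $4r$. If $r\le d(u,v)<2r$, every geodesic between $u$ and $v$ contains a point $b\in H_r$, and $u,v\in B(b,2r)$.

1. Colour $H_r$ greedily with few colours, so that points of the same colour are at distance more than $4r$. For a given colour, the balls $B(b,2r)$ are disjoint. Take a breadth-first search tree rooted at $b$ in each of them, and extend this forest to a spanning tree. For $u,v,b$ as above, the tree associated with $r$ and the colour of $b$ joins $u$ to $v$ by a path of length at most $d(u,b)+d(b,v)=d(u,v)$.

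2. Take $S(u)=\{u\}\cup\bigcup_r\big(H_r\cap B(u,2r)\big)$. The label of $u$ lists the names of the points $b\in S(u)$ and the numbers $d(u,b)$. Then $d(u,v)$ is the minimum of $d(u,b)+d(b,v)$ over $b\in S(u)\cap S(v)$.

3. A geodesic from $y$ to $x$ first steps to one of the at most $J$ neighbours of $y$, and is descending afterwards. By Lemma \ref{lem:reach} with $a=1$, the union of all these geodesics has at most $CJ^4(d(x,y)+1)$ vertices. Let $r_0$ be the power of $2$ in $(r/2,r]$. If $u\in B(z,r)$ is the midpoint of a geodesic of length $2r$, it lies on a geodesic between two points of $H_{r_0}\cap B(z,3r_0)$. There are few such pairs of points.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:uipt}]
Let $\Delta_k$ be the hull of radius $10k$ of the UIPT, and $n=k^{12}$. The statements only involve vertices within distance $4k$ of the root and their mutual distances. Hence their validity is the same in all triangulations that have $\Delta_k$ as a hull.

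M\'enard's formula \cite[Theorem 1]{Me} can be written
\[
\mathbb E\big[\Phi(u)^{|\Delta_k|}\big]=\Phi\big((10k+1)u\big),\qquad\text{where }\Phi(u)=\frac{3^{3/2}\cosh u}{(\cosh^2u+2)^{3/2}}=1-\frac{u^4}6+o(u^4).
\]
So $\mathbb E|\Delta_k|=(10k+1)^4$ and $\mathbb P(|\Delta_k|>k^6)\le Ck^{-2}$.

Let $\Delta$ be a possible hull with $|\Delta|\le k^6$ and perimeter $q$. By \cite[Lemma 1]{Me}, $\mathbb P(\Delta_k=\Delta)\le C\sqrt q\,\alpha^{-q}\rho^{|\Delta|}$. By \eqref{eq:count}, this is at most $C$ times the probability that $\Delta$ is a hull of $\mathbf T_n$ around its root. The latter events are disjoint for distinct $\Delta$, since the complement of $\Delta$ contains more than half of the vertices. The probability that one of the statements fails is therefore at most $Ck^{-2}+C\exp(-c\log^2k)$, and we conclude with the Borel--Cantelli lemma.
\end{proof}

\end{document}
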